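\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sd}{\,\triangle\,}
\newcommand{\avg}[1]{\langle #1\rangle}

\title{Sharp Spherical Asymptotics for the\\ Rotor-Router Model in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the rotor-router aggregate in $\Z^2$, with clockwise rotors that initially all point the same way, stays within a bounded distance of a disc. This answers a question of Propp, and the proof works in all dimensions $d\ge2$. We also show that the previous logarithmic bound is attained for other initial rotors. For arbitrary rotor stacks of bounded discrepancy, the rescaled aggregate of $n$ particles differs from a ball by a set of volume $O(n^{-1/d}\sqrt{\log n})$, and this rate is optimal.
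\end{abstract}

\section{Introduction}

Let $d\ge2$, and give each site $x\in\Z^d$ an infinite stack $\varepsilon_1(x),\varepsilon_2(x),\ldots$ of vectors from $\{\pm e_1,\ldots,\pm e_d\}$. The $k$-th departure from $x$ is a step to $x+\varepsilon_k(x)$. Particles are released one after another from the origin $o$, and each settles at the first vacant site it meets. Let $A_n$ be the set occupied by the first $n$ particles. Independent uniform stack entries give internal DLA, whose limit shape is a ball \cite{LBG}. In Propp's \emph{rotor-router model}, the stacks run periodically through the $2d$ directions in a fixed cyclic order, and the starting point in the cycle is the initial rotor at $x$. More generally, the stacks have \emph{discrepancy at most $D$} if for every $x$ and $m$, each direction occurs among $\varepsilon_1(x),\ldots,\varepsilon_m(x)$ a number of times that is within $D$ of $m/2d$.

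Write $B(z,t)$ for the open Euclidean ball of radius $t$ about $z$, and $B(t)=B(o,t)$. Throughout, $r$ is defined by $n=\omega_dr^d$, where $\omega_d$ is the volume of $B(1)$. Let $B$ be the centered ball of volume one, $A^\Box$ the union of the unit cubes centered at the points of $A$, and $\mathcal L$ Lebesgue measure.

Levine and Peres \cite{LP05} proved that $\mathcal L(n^{-1/d}A_n^\Box\sd B)$ decays like a small power of $n$ for stacks of bounded discrepancy. In \cite{LP09} they showed that $A_n$ contains a lattice ball of radius $r-O(\log r)$, which improves the rate to $O(n^{-1/d}\log n)$. The strongest earlier result we know is \cite[Theorem 4.1]{LP17}: for the rotor-router model with any cyclic order and any initial rotors,
\begin{equation}\label{LP}
B(r-C\log r)\cap\Z^d\subset A_n\subset B(r+C\log r).
\end{equation}
Simulations in the plane \cite{DF,FL} suggest that the error is bounded. The question whether this is so is raised in \cite{DF,JLS,LP17,Propp}. Propp \cite{Propp} poses it for clockwise or counterclockwise rotors that are initially aligned, and records the conjecture that the center of mass then tends to $(\frac12,\frac12)$, in suitable coordinates. Our main result settles both points.

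\begin{theorem}\label{bounded}
Suppose that all sites of $\Z^d$ have the same stack $(\varepsilon_k)$, that $\varepsilon_1,\ldots,\varepsilon_d$ lie along the $d$ different axes, and that $\varepsilon_{k+d}=-\varepsilon_k$ for all $k$. There is a constant $C=C(d)$ such that for all $n$,
\[ B(r-C)\cap\Z^d\subset A_n\subset B(r+C). \]
In particular $\mathcal L(n^{-1/d}A_n^\Box\sd B)=O(n^{-1/d})$. Moreover,
\[ \frac1n\sum_{x\in A_n}x\to\frac12(\varepsilon_1+\cdots+\varepsilon_d). \]
\end{theorem}

In $\Z^2$ the hypothesis says exactly that the rotors start out aligned and all turn clockwise, or all counterclockwise. In the full generality of \cite{LP05} we obtain the following rate.

\begin{theorem}\label{rate}
For any stacks of discrepancy at most $D$ and all $n\ge2$,
\[ \mathcal L(n^{-1/d}A_n^\Box\sd B)\le C(d)\,D\,n^{-1/d}\sqrt{\log n}. \]
\end{theorem}

Call the periodic stack $e_1,\ldots,e_d,-e_1,\ldots,-e_d,\ldots$ \emph{standard}, and its negative \emph{opposite}. The two have the same cyclic order and differ only in the initial rotor. Mixing them shows that neither (\ref{LP}) nor the dependence on $n$ in Theorem~\ref{rate} can be improved. In particular, Theorem~\ref{bounded} is false for general initial rotors.

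\begin{theorem}\label{sharp}
There is a constant $c=c(d)>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(a)] If the stack at $x$ is standard when $x_1x_2\ge0$ and opposite otherwise, then $A_n$ omits a site of $B(r-c\log r)$ and contains a site outside $B(r+c\log r)$.
\item[(b)] For some assignment of standard and opposite stacks, depending on $n$, we have $\mathcal L(n^{-1/d}A_n^\Box\sd B)\ge c\,n^{-1/d}\sqrt{\log n}$.
\end{enumerate}
\end{theorem}

We do not compute the constant in Theorem~\ref{bounded}. We also leave open whether the fluctuations are bounded for aligned rotors with a cyclic order such as North, South, East, West, for which $\varepsilon_{k+d}\ne-\varepsilon_k$.

The logarithm in (\ref{LP}) arises because the rounding errors of the rotors at each dyadic distance from a boundary point can displace that point by a constant. We remove the scales above $\sqrt r$ and those below $\sqrt r$ by different arguments. Above $\sqrt r$, we show that the errors cancel on cubes (Proposition~\ref{cancel}). The routing rule is monotone, and it is symmetric under a point reflection combined with a half-turn of every rotor. Comparing the aggregate with its own reflections forces the centered error to have small mean. Below $\sqrt r$, a sphere of radius $r$ is flat up to a bounded error, and we compare $A_n$ with translates of a larger aggregate.

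Several of the tools are borrowed. The odometer, its relation to the flow of particles, and the comparison with the divisible sandpile come from \cite{LP09}, where the use of the odometer is credited to Cook. Testing the occupied set against harmonic functions is as in \cite{HP,JLS}. Lemma~\ref{translate} uses the least action principle of \cite{FL}. Section~\ref{sec:cancel} adapts Minty's monotonicity method \cite{Minty} and the div-curl argument of Murat and Tartar \cite{Murat}. The factor $\sqrt{\log n}$ is analogous to the growth of Bloch functions in Makarov's work \cite{Makarov}.

\section{Convergence to a Ball}

Constants $c,C$ and those implied by $O(\cdot)$ depend only on $d$, unless we say otherwise. We assume that $r$ is large, since smaller values are absorbed in the constants. Put $B_n=B(r)\cap\Z^d$ and $\one=(1,\ldots,1)$.

We identify an edge of $\Z^d$ with its midpoint $y$. An edge parallel to $e_i$ has \emph{type} $i$ and endpoints $y^\pm=y\pm e_i/2$. A \emph{field} is a real function on edges. A vector $\xi\in\R^d$ is regarded as the field equal to $\xi_i$ on edges of type $i$. For a function $v$ on sites and a field $Z$, let
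\[ \nabla v(y)=v(y^+)-v(y^-),\qquad \dv Z(x)=\sum_{i=1}^d\big(Z(x+\tfrac12e_i)-Z(x-\tfrac12e_i)\big), \]
and $\Delta=\dv\nabla$. Derivatives in $\R^d$ are denoted by $\partial$.

The \emph{odometer} $u(x)=u_n(x)$ is the number of departures from $x$ by the first $n$ particles. Let $U=u/2d$, and let $J(y)$ be the number of steps from $y^+$ to $y^-$ minus the number from $y^-$ to $y^+$. Then
\[ \dv J=1_{A_n}-n\delta_o,\qquad J=\nabla U+\beta,\quad\text{where }|\beta|\le2D. \]

Let $G(x)=|x|^{2-d}/(d(d-2)\omega_d)$ for $d\ge3$, and $G(x)=-\frac1{2\pi}\log|x|$ for $d=2$. There is a function $g$ on $\Z^d$ with
\begin{equation}\label{green}
\Delta g=-\delta_o,\qquad g(x)=G(x)+O(|x|^{-d});
\end{equation}
see \cite[Chapter 4]{LL}. Define
\[ f(x)=n\big(G(x)-G(re_1)\big)+\frac{|x|^2-r^2}{2d}. \]
The radial derivative of $f$ is $-(r^d-|x|^d)/(d|x|^{d-1})$. Hence, for $t=r-|x|\ge0$, we have $f\ge t^2/2$, and $f=t^2/2+O(t^3/r)$ if $t\le r/2$.

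We use the following facts about the divisible sandpile of mass $n$, from \cite[Theorem 1.3]{LP09} and \cite[Section 2.3]{LP17}. There are functions $F\ge0$ and $0\le\sigma\le1$ on $\Z^d$ and a constant $c_0$ such that $\Delta F=\sigma-n\delta_o$. Moreover $\sigma=1$ on $\{F>0\}$ and on $B(r-c_0)$, both functions vanish outside $B(r+c_0)$, and
\begin{equation}\label{Ff}
F(x)=f(x)+O(r^d/|x|^d),\qquad x\in B_n\setminus\{o\}.
\end{equation}
Since $F-|x|^2/2d$ is superharmonic, the minimum principle in $B(r/3)$ gives $F\ge r^2/6$ there. Thus
\begin{equation}\label{Flower}
F(x)\ge\tfrac16(r-|x|)^2-C,\qquad x\in B_n.
\end{equation}
The differences $w=U-F$ and $\mu=1_{A_n}-\sigma$ satisfy
\begin{equation}\label{basic}
\dv(\nabla w+\beta)=\mu.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{rate}]
Necessarily $D\ge\frac12$, so $h:=2D\sqrt{\log r}\ge1$. Let
\[ R=r+c_0+h,\qquad\Lambda(x)=h(R^2-|x|^2)/R. \]
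Then $\Delta\Lambda<0$, and $h(R-|x|)\le\Lambda(x)\le2h(R-|x|)$ for $|x|\le R$. For $0\le\tau\le1$, put $W=w+\tau\Lambda$ and $E_\tau=\{x:F(x)>0,\ W(x)<0\}$.

If $x'\notin E_\tau$ is adjacent to $E_\tau$, then $W(x')\ge0$. Indeed, if $F(x')=0$ then $w(x')\ge0$, and $\Lambda(x')\ge0$ because $|x'|\le R$. On $E_\tau$ we have $\sigma=1$, so $\dv(\nabla W+\beta)\le-1_{A_n^c}$ there. Summing over $E_\tau$ gives
\[ |E_\tau\setminus A_n|\le\sum_{x\in E_\tau}\ \sum_{x'\sim x,\ x'\notin E_\tau}\big(2D+W(x)-W(x')\big). \]
Each term is at most $2D-|W(x)|$. Since $E_1\subset E_\tau$, it follows that
\[ |E_1\setminus A_n|\le4dD\;\#\{x:F(x)>0,\ |w(x)+\tau\Lambda(x)|\le2D\}. \]
A given $x$ is counted for a set of $\tau$ of measure at most $4D/\Lambda(x)$. Integrating over $\tau$,
\[ |E_1\setminus A_n|\le16dD^2\sum_{x:F(x)>0}\frac1{\Lambda(x)}\le\frac{CD^2r^{d-1}\log r}{h}. \]

If $x\in B_n\setminus A_n$, then $w(x)=-F(x)$. By (\ref{Flower}), such an $x$ lies in $E_1$ unless $r-|x|\le Ch$. Therefore
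\[ |B_n\setminus A_n|\le Cr^{d-1}\big(h+D^2h^{-1}\log r\big)\le CDr^{d-1}\sqrt{\log r}. \]
Finally, $|A_n|=n=|B_n|+O(r^{d-1})$, and
\begin{equation}\label{volume}
n\,\mathcal L(n^{-1/d}A_n^\Box\sd B)=|A_n\sd B_n|+O(r^{d-1}).
\end{equation}
These estimates give the theorem.
\end{proof}

\section{Bounded Fluctuations}

From now on every stack is standard or opposite, and we write $\chi(x)=1$ or $-1$ accordingly. After a symmetry of the lattice, Theorem~\ref{bounded} concerns the case $\chi\equiv1$.

A function $v$ on sites and a field $Z$ are extended to $\R^d$ by setting $v^\Box=v(x)$ and $Z^\Box=(Z(x+e_i/2))_{i=1}^d$ on the cell $x+[-\frac12,\frac12)^d$. The centered rounding error is the bounded vector field
\[ b=\beta^\Box+\tfrac12\chi^\Box\one. \]
Let $s=\sqrt r$. By (\ref{LP}), we can fix $\ell=C\log r$ so that $1_{A_n}=\sigma=1$ on $B(r-\ell)$, both $w$ and $\beta^\Box$ vanish outside $B(r+\ell)$, and $\mu^\Box$ vanishes outside the shell
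\[ \Sigma=\{y:\big||y|-r\big|<\ell\}. \]
Cubes have sides parallel to the axes, and $jK$ is the cube concentric with $K$ and $j$ times as wide. The heart of the argument is the following estimate, which is proved in Section~\ref{sec:cancel}.

\begin{prop}\label{cancel}
Fix $0<\eta<1$ and let $\delta=1/(8d^2)$. Let $K$ be a cube of side $L$, where $s\le L\le r^{4/5}$. If $5K\subset B(r-\ell)\setminus B(\eta r)$ and $\chi$ is constant on $5K$, then
\[ \Big|\int_Kb\,\Big|\le C(d,\eta)\,L^d\,(s/L)^\delta. \]
\end{prop}

We first express $w$ in terms of $\beta$. Let $G_r(x,y)$ be the Green function of $B(r)\subset\R^d$. Its explicit formula gives the classical bounds
\begin{equation}\label{Gr}
|\partial_x^j\partial_y^kG_r(x,y)|\le C|x-y|^{2-d-j-k},\qquad1\le j+k\le3.
\end{equation}
For $x\in\R^d$ define
\begin{equation}\label{wtilde}
\tilde w(x)=-\int G(y-x)\mu^\Box(y)\,dy-\int\partial G(y-x)\cdot\beta^\Box(y)\,dy.
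\end{equation}

\begin{lemma}\label{represent}
Both $w$ and $\tilde w$ are $O(\log^3r)$ on $\{r\le|x|\le2r\}$, and for $x\in B_n$,
\[ w(x)=-\int_{B(r)}\partial_yG_r(x,y)\cdot\beta^\Box(y)\,dy+O(\log^3r). \]
\end{lemma}

\begin{proof}
Since $w$ has finite support, (\ref{basic}) and summation by parts give
\[ w(x)=-\sum_yg(y-x)\mu(y)-\sum_y\nabla g(y-x)\beta(y). \]
Compare this with (\ref{wtilde}) cell by cell. By (\ref{green}), the coefficients of $\mu(y)$ differ by $O((1+|x-y|)^{1-d})$, and those of $\beta(y)$ by $O((1+|x-y|)^{-d})$. The same bounds hold for the change in the coefficients of (\ref{wtilde}) when $x$ moves by $O(1)$. For $x\in B(3r)$, the first bound sums over $\Sigma$ to $O(\ell\log r)$, and the second sums over $B(r+\ell)$ to $O(\log r)$. So in $B(3r)$ we have $\tilde w=w+O(\log^2r)$ at lattice points, and $\tilde w$ changes by $O(\log^2r)$ over bounded distances. As $w=0$ outside $B(r+\ell)$, the first assertion follows.

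The function
\[ \tilde w(x)+\int_{B(r)}G_r(x,y)\mu^\Box(y)\,dy+\int_{B(r)}\partial_yG_r(x,y)\cdot\beta^\Box(y)\,dy \]
is harmonic in $B(r)$ with boundary values $\tilde w$, so it is $O(\log^3r)$. The first integral is bounded in absolute value by $\int_{\Sigma\cap B(r)}G_r(x,y)\,dy$, which is $O(\ell^2)$ by solving the radial Poisson equation.
\end{proof}

Say that $\chi$ is \emph{tame} if, whenever $|z|=r$ and $s\le L\le R\le r$, the points of $B(z,R)$ within distance $L$ of a discontinuity of $\chi^\Box$ have total volume at most $C_0R^d(L/R)^{1/2}$. In all our applications $C_0$ depends only on $d$.

\begin{lemma}\label{scales}
Let $\chi$ be tame, $|z|=r$ and $t\ge s$. Let $\Psi$ be a smooth vector field on $\Omega=B(r)\setminus B(z,t)$ with $|\Psi(y)|\le|y-z|^{-d}$ and $|\partial\Psi(y)|\le|y-z|^{-d-1}$. Then $\int_\Omega\Psi\cdot b=O(1)$.
\end{lemma}

\begin{proof}
Split $\Omega$ into the pieces $\Omega_R=\{y\in\Omega:R\le|y-z|<2R\}$, for $R=t,2t,4t,\ldots$. Each piece contributes $O(1)$, which suffices for the boundedly many nonempty pieces with $R\ge r/8$.

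For $R<r/8$, tile space by cubes of side $L=\sqrt{Rs}$. Retain the tiles $K$ such that $5K\subset\Omega_R\cap B(r-\ell)$ and $\chi^\Box$ is constant on $5K$. The rest of $\Omega_R$ lies within $O(L)$ of one of three spheres or of a discontinuity of $\chi^\Box$. It therefore has volume $O(R^d(L/R)^{1/2})$. On a retained tile, $\Psi$ is within $O(LR^{-d-1})$ of a constant, and Proposition~\ref{cancel} applies with $\eta=\frac12$. Hence $\Omega_R$ contributes
\[ O\big((s/L)^\delta+(L/R)^{1/2}\big)=O\big((s/R)^{\delta/2}\big), \]
and these bounds have a bounded sum.
\end{proof}

For the rest of this section, $\chi\equiv1$.

\begin{lemma}\label{odometer}
For all $x\in\Z^d$ we have $|w(x)|\le C\max(s,\,r-|x|)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{represent} we may assume $x\in B_n$. Let $t=\max(s,r-|x|)$, and let $z$ be a point of the sphere $|z|=r$ nearest to $x$. Since $\int_{B(r)}\partial_yG_r(x,y)\,dy=0$, we can replace $\beta^\Box$ by $b$ in Lemma~\ref{represent}. By (\ref{Gr}), the region $|y-z|<2t$ contributes $O(t)$ to the integral.

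For $|y-z|\ge2t$, use $G_r(z,\cdot)=0$ and integrate (\ref{Gr}) along the segment from $z$ to $x$. This gives $|\partial_y^kG_r(x,y)|\le Ct|y-z|^{1-d-k}$ for $k=1,2$. By Lemma~\ref{scales}, this region also contributes $O(t)$.
\end{proof}

The first consequence is that the boundary of $A_n$ passes close to the sphere somewhere in every window of width $s$.

\begin{lemma}\label{window}
If $|z|=r$, then $B(z,s)$ contains a site $x\in A_n$ with $|x|\ge r-C$, and a site $x\notin A_n$ with $|x|\le r+C$.
\end{lemma}

\begin{proof}
Choose a smooth $0\le\psi\le1$ supported in $B(z,s)$ and equal to $1$ on $B(z,s/2)$, with $|\partial^k\psi|\le Cs^{-k}$ for $k=1,2$. By (\ref{basic}) and Lemma~\ref{odometer},
\[ \sum\psi\mu=\sum w\Delta\psi-\sum\beta\nabla\psi=O(s^{d-1}). \]
Let $h$ be a large constant. Suppose that all sites of $B(z,s)$ with $|x|\le r+h$ belong to $A_n$. Then $\mu\ge0$ on $B(z,s)$, and $\mu=1$ at the sites of $B(z,s/2)$ with $r+c_0\le|x|\le r+h$. Thus $\sum\psi\mu\ge chs^{d-1}$, a contradiction. Similarly, if no site of $B(z,s)$ with $|x|\ge r-h$ belongs to $A_n$, then $\sum\psi\mu\le-chs^{d-1}$.
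\end{proof}

The second consequence is a comparison between aggregates of different sizes.

\begin{lemma}\label{translate}
There is a constant $C_1$ with the following property. Let $n'=\omega_dr'^d$ be an integer with $r\le r'\le3r$. If $v\in\Z^d$ and $|v|\le r'-r-C_1$, then $A_n+v\subset A_{n'}$.
\end{lemma}

\begin{proof}
Let $\Omega=\{x\in\Z^d:|x|>r-s\}$. We first show that
\begin{equation}\label{order}
u_n(x)\le u_{n'}(x+v)
\end{equation}
when $x\notin\Omega$ is adjacent to $\Omega$. For such $x$ we have $t:=r-|x|\in[s,s+1]$ and $t':=r'-|x+v|\ge t+C_1$. If $|x+v|\ge r'/3$, then (\ref{Ff}) and Lemma~\ref{odometer} give a constant $C_2$ such that
\[ \frac{u_n(x)}{2d}\le\frac{t^2}2+C_2t,\qquad\frac{u_{n'}(x+v)}{2d}\ge\frac{t'^2}2-C_2t'. \]
Here we used $t^3/r=O(t)$. So (\ref{order}) holds with $C_1=2C_2$. If $|x+v|<r'/3$, then the left side of (\ref{order}) is $O(r)$, while the right side is at least $cr^2$.

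Next we extend (\ref{order}) to $\Omega$. If it fails, run the process with $n$ particles up to the first step that makes the number of departures from some $x\in\Omega$ exceed $u_{n'}(x+v)$. Just before that step, $x$ holds two particles, so it has received $u_{n'}(x+v)+2$. Each neighbor $x'$ of $x$ has emitted at most $u_{n'}(x'+v)$ particles. All stacks are equal, so $x+v$ receives at least $u_{n'}(x+v)+2$ particles in the process with $n'$ particles. This is impossible, because $x+v$ ends with at most one.

A site $x\in A_n\cap\Omega$ receives a particle. By (\ref{order}) at its neighbors, so does $x+v$ in the larger process, and hence $x+v\in A_{n'}$. If $x\notin\Omega$, then $|x+v|\le r'-s$, and $x+v\in A_{n'}$ by (\ref{LP}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Let $2r\le r'\le3r$ and let $\nu$ be a unit vector. Suppose that
\[ x\in A_n\cap B(r\nu,\sqrt r),\qquad x'\in\big(\Z^d\setminus A_{n'}\big)\cap B(r'\nu,\sqrt{r'}). \]
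The angle between $x$ and $x'$ is $O(r^{-1/2})$, so $|x'-x|^2=(|x'|-|x|)^2+O(r)$. As $|x'|-|x|\ge r/2$, we get $|x'-x|\le|x'|-|x|+C$. On the other hand, Lemma~\ref{translate} forces $|x'-x|>r'-r-C_1$. Therefore
\begin{equation}\label{transfer}
|x|-r\le|x'|-r'+C.
\end{equation}

For the outer bound, let $x\in A_n$ with $|x|\ge r$. By (\ref{LP}), $x\in B(r\nu,\sqrt r)$ for $\nu=x/|x|$. Take $n'=2^dn$, and use Lemma~\ref{window} to choose $x'$ as above with $|x'|\le r'+C$. Then (\ref{transfer}) gives $|x|\le r+C$.

For the inner bound, let $n'$ be large, and let $x'\notin A_{n'}$ with $|x'|\le r'$. By (\ref{LP}), $x'\in B(r'\nu,\sqrt{r'})$ for $\nu=x'/|x'|$. Take $n=\lfloor2^{-d}n'\rfloor$, and use Lemma~\ref{window} to choose $x$ as above with $|x|\ge r-C$. Then (\ref{transfer}) gives $|x'|\ge r'-C$.

Finally, summation by parts shows that
\[ \sum_{x\in A_n}x=\sum_xx\dv J(x)=-\int\beta^\Box=\frac n2\one-\int_{B(r)}b+o(n). \]
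Tile $B(r)\setminus B(\eta r)$ by cubes of side $r^{3/4}$. Proposition~\ref{cancel} applies to all of them outside a set of volume $o(n)$, so $|\int_{B(r)}b|\le C\eta^dn+o(n)$. Since $\eta$ is arbitrary, the center of mass tends to $\frac12\one$.
\end{proof}

\section{Lower Bounds for Other Initial Rotors}

For a unit vector $\nu$, put $z=r\nu$ and $x=(r+s)\nu$, and define
\[ P_\nu(y)=\frac{\nu\cdot(x-y)}{|x-y|^d},\qquad I(\nu)=\int P_\nu\,\mu^\Box. \]
The integral $I(\nu)$ measures the displacement of the boundary near $z$. For $y\in\Sigma$ we have $\nu\cdot(x-y)=s+|y-z|^2/2r+O(\ell)$, and so
\begin{equation}\label{P}
0<P_\nu(y)\le C\,\frac{s+|y-z|^2/r}{(s+|y-z|)^d}.
\end{equation}
The right side has a bounded integral in $y$ over any centered sphere in $\Sigma$. It also has a bounded integral in $z$ over the sphere $|z|=r$. The first fact shows that, for $a\ge0$,
\begin{equation}\label{Ibounds}
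\begin{aligned}
A_n\subset B(r+a)&\ \Longrightarrow\ I(\nu)\le C(a+1),\\
B(r-a)\cap\Z^d\subset A_n&\ \Longrightarrow\ I(\nu)\ge-C(a+1).
\end{aligned}
\end{equation}
The second shows that
\begin{equation}\label{IL1}
\int_{|z|=r}|I(z/r)|\,dz\le C\sum|\mu|\le C|A_n\sd B_n|+Cr^{d-1}.
\end{equation}

\begin{lemma}\label{displacement}
If $\chi$ is tame, then $I(\nu)=\frac12\int_{B(r)}\chi^\Box\,\one\cdot\partial P_\nu+O(1)$.
\end{lemma}

\begin{proof}
The function $\tilde w$ is harmonic and $O(\log^3r)$ in $B(x,s/2)$, so $\partial\tilde w(x)=O(1)$. Differentiating (\ref{wtilde}) at $x$ in the direction $\nu$ yields
\[ I(\nu)=-\int\partial P_\nu\cdot\beta^\Box+O(1). \]
On $B(r+\ell)$ we have $|\partial^kP_\nu(y)|\le C(s+|y-z|)^{1-d-k}$ for $k=1,2$. So the region outside $B(r)$ contributes $O(\ell/s)$. Inside $B(r)$, substitute $\beta^\Box=b-\frac12\chi^\Box\one$. The contribution of $b$ is $O(1)$, by the pointwise bound on $B(z,s)$ and by Lemma~\ref{scales} elsewhere.
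\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
(a) The discontinuities of $\chi^\Box$ lie within distance $1$ of two hyperplanes, so $\chi$ is tame. Take $\nu=\pm e_2$. In Lemma~\ref{displacement} we may replace $\chi^\Box$ by $\pm\sgn y_1$ at a cost of $O(1)$, since the two functions differ only where $|y_1|\le1$ or $|y-z|\ge r/2$.

The function $P_\nu$ is even in $y_1$, so only $\partial_1P_\nu$ contributes to the resulting integral. Integrate by parts on each half-ball. The boundary term on the sphere is $O(1)$ by (\ref{P}), and we obtain
\[ I(\pm e_2)=\mp\int_{B(r)\cap\{y_1=0\}}P_\nu+O(1). \]
The integrand is positive. It is at least $c|y-z|^{1-d}$ on the truncated cone
\[ \{y:s\le|y-z|\le r/2,\ |y-z|\le2\nu\cdot(z-y)\}\subset B(r). \]
Hence the integral is at least $c\log r$, and (\ref{Ibounds}) gives both assertions.

(b) Let $k_0=k_0(d)$ be large. For each integer $k$ with $s\le2^k\le r/4$, partition space into a grid of cubes of side $2^{k-k_0}$ that are unions of cells. Keep the cubes contained in $\{2^k<r-|y|<2^{k+1}\}$, and call them generation $k$. Let $\chi$ equal an independent uniform sign on each kept cube, and $1$ elsewhere.

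Every outcome is tame. Indeed, within $B(z,R)$, the $L$-neighborhoods of the faces of all generations with $2^k\le L$ have total volume $O(LR^{d-1})$. Each generation with $L<2^k\le2R$ adds $O(LR^{d-1})$, and later generations add nothing. The total is $O(LR^{d-1}\log(4R/L))$.

Suppose that $\nu\cdot\one\ge\frac12$. At $y=(r-\frac32\,2^k)\nu$ we have $\partial P_\nu(y)=(d-1)|x-y|^{-d}\nu$, and $|x-y|\le\frac52\,2^k$. Also $|\partial^2P_\nu|\le C2^{-k(d+1)}$ throughout generation $k$. So if $k_0$ is large enough, the grid cube $K$ containing $y$ is kept and satisfies $\int_K\one\cdot\partial P_\nu\ge c$.

By Lemma~\ref{displacement}, $I(\nu)$ is within $O(1)$ of a deterministic number plus a linear combination of the independent signs. At least $c\log r$ of the coefficients exceed $c$. By symmetry and Khintchine's inequality, $\mathbb E|I(\nu)|\ge c\sqrt{\log r}-C$. Integrating over these $\nu$ and using (\ref{IL1}), we find that $\mathbb E|A_n\sd B_n|\ge cr^{d-1}\sqrt{\log r}$. Some choice of signs does at least this well, and (\ref{volume}) completes the proof.
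\end{proof}

\section{Cancellation of the Rounding Errors}\label{sec:cancel}

This section proves Proposition~\ref{cancel}. From the previous two sections we use only the notation, (\ref{Gr}) and Lemma~\ref{represent}. Constants may now depend on $\eta$.

Reflecting the whole process through the origin exchanges the two kinds of stack and replaces $\beta(y)$ by $-\beta(-y)$. So we may assume that $\chi=1$ on $5K$. We may also assume that $M=L/s$ is large. Set
\[ \epsilon=M^{-1/(4d^2)},\qquad\rho=\lceil\epsilon s\rceil,\qquad V=\lceil\epsilon^2s\rceil. \]
Since $M\le s$, we have $\epsilon^2s\ge1$. Each of $1/\rho$, $V/\rho$, $\rho/L$ and $\rho^2/r$ is $O(\epsilon)$.

The plan is as follows. Comparing $u$ with a reflected copy of itself gives a quadratic inequality involving a vector $\xi$, which is determined by the center of the reflection. Near most points, moving that center by $O(V)$ makes $\xi$ essentially arbitrary (Lemma~\ref{generic}). The best choice of $\xi$ bounds the square of the local mean of $b$ by a covariance (Lemma~\ref{minty}). This covariance averages almost to zero over $K$ (Lemma~\ref{average}). We begin with two preliminary estimates.

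\begin{lemma}\label{energy}
There is a vector $p\in\R^d$ with $\sum_{y\in3K}(\nabla w-p)(y)^2\le CL^d$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{represent} to $x\in4K$. By (\ref{Gr}), the integral over $5K$ is $O(L)$, and the integral over the rest of $B(r)$ has second derivatives $O(1/L)$ in $x$. Hence there is an affine function, with slope $p$ say, whose difference $v$ from $w$ is $O(L)$ on $4K$. We have $\dv(\nabla v+\beta)=0$ there. Sum this equation against $\psi^2v$, where $\psi$ is a cutoff between $3K$ and $4K$. This yields Caccioppoli's inequality
\[ \sum_{3K}(\nabla v)^2\le CL^{-2}\sum_{4K}v^2+C\sum_{4K}\beta^2\le CL^d.\qedhere \]
\end{proof}

Define the fields
\[ X=\nabla w-p,\qquad Y=X+\beta+\tfrac12. \]
Then $X$ is a gradient, $\dv Y=0$ on $5K$, the difference $Y-X$ is bounded, and
\begin{equation}\label{XY}
\nabla U=\nabla F+p+X,\qquad J+\tfrac12=\nabla F+p+Y.
\end{equation}

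\begin{lemma}\label{parts}
Let $\psi$ be a compactly supported function on $\R^d$ with Lipschitz constant $\lambda$. Let $Z$ be a field with $\dv Z=0$ on the support of $\psi$, and let $v$ be a function on $\Z^d$. Then
\begin{equation}\label{parts1}
\Big|\sum\psi Z\nabla v\Big|\le\lambda\sum_y|Z(y)|\max\big(|v(y^+)|,|v(y^-)|\big),
\end{equation}
where the sum on the right is over edges within distance $1$ of the support. For $t\in\Z^d$,
\begin{equation}\label{parts2}
\Big|\sum_y\psi(y)Z(y)\big(\nabla v(y+t)-\nabla v(y)\big)\Big|\le C\lambda|t|\,\|Z\|\,\|\nabla v\|,
\end{equation}
where the norms are $\ell^2$ norms over edges within $\ell^\infty$ distance $|t|_\infty+2$ of the support.
\end{lemma}

\begin{proof}
We have $\sum Z\nabla(\psi v)=0$ and $|\nabla(\psi v)(y)-\psi(y)\nabla v(y)|\le\lambda\max|v(y^\pm)|$. This proves (\ref{parts1}). Apply it to $v(\cdot+t)-v$, which is a sum of at most $d|t|$ increments of $v$ along a lattice path. Cauchy--Schwarz then gives (\ref{parts2}).
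\end{proof}

Centers of reflection will be points $z\in\frac12\Z^d$. Let $H(z)=\partial^2f(z)$. Call $z$ \emph{generic} if the points $H(z)j$, for $j\in\Z^d$ with $|j|_\infty\le V$, are $\epsilon$-dense in the torus $\R^d/\Z^d$ for the supremum distance. Note that $|\partial^kf|\le Cr^{2-k}$ near $5K$ for $k=2,3,4$.

\begin{lemma}\label{generic}
All but $O(\epsilon L^d)$ points of $\frac12\Z^d\cap2K$ are generic.
\end{lemma}

\begin{proof}
Write $H=H(z)$. The Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT} bounds the box discrepancy of the points $Hj$ by
\[ \frac CT+C\sum_{0<|k|_\infty\le T}\Big|(2V+1)^{-d}\sum_{|j|_\infty\le V}e^{2\pi i\,k\cdot Hj}\Big|, \]
for any integer $T\ge1$. As $H$ is symmetric, the $k$-th term is at most $1/(V\|Hk\|_{\mathbb T})$, where $\|\cdot\|_{\mathbb T}$ is the supremum distance to $\Z^d$. Take $T=\lceil C\epsilon^{-d}\rceil$ and $\lambda=C'\epsilon^{-d^2-d}/V$, with $C$ and then $C'$ large. If $\|Hk\|_{\mathbb T}\ge\lambda$ for all $0<|k|_\infty\le T$, then the discrepancy is less than $\epsilon^d$, and $z$ is generic. Observe that $\lambda\le1$.

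Fix $k\ne0$. The Jacobian matrix of $z\mapsto H(z)k$ is $n\,\partial^2(k\cdot\partial G)(z)$. It does not vanish. Indeed, by homogeneity its product with $z$ is $-dn\,\partial^2G(z)k$, and $\partial^2G(z)$ is invertible. By compactness and scaling, some entry of the Jacobian has absolute value at least $c|k|/r$ at the center of $K$. Since $L\le r^{4/5}$, this persists throughout $2K$ with a smaller $c$.

Thus, along every line in a suitable coordinate direction, one component of $H(z)k$ is monotone in $2K$ with slope of order $|k|/r$. It comes within $\lambda$ of an integer on $O(|k|)$ intervals, each of length $O(\lambda r/|k|)$. The proportion of $z\in\frac12\Z^d\cap2K$ with $\|H(z)k\|_{\mathbb T}<\lambda$ is therefore $O((\lambda r+T)/L)$. Summing over $k$, the proportion of nongeneric points is at most
\[ CT^d\,\frac{\lambda r+T}L\le\frac{C\epsilon^{-2d^2-d-2}}M=C\epsilon^{2d^2-d-2}\le C\epsilon.\qedhere \]
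\end{proof}

We form local averages with the even kernel
\[ \phi(y)=\prod_{i=1}^d\rho^{-1}(1-|y_i|/\rho)_+. \]
Its Lipschitz constant is $O(\rho^{-d-1})$, and it has sum $1$ over every translate of $\Z^d$. For a field $Z$ and $z\in\frac12\Z^d$, let
\[ \avg Z_z=\sum_y\phi(y-z)Z(y),\qquad Z^z(y)=Z(y)+Z(2z-y). \]
Let $\bar Z(z)\in\R^d$ be the vector whose $i$-th coordinate is the part of $\avg Z_z$ coming from edges of type $i$. For $\xi\in\R^d$ define
\[ S(z,\xi)=\big\langle(\xi+X^z)(\xi+Y^z)\big\rangle_z. \]
The map $y\mapsto2z-y$ preserves edge types and the weights $\phi(y-z)$. Hence
\begin{equation}\label{expand}
S(z,\xi)=|\xi|^2+2\xi\cdot(\bar X+\bar Y)(z)+2\avg{XY}_z+2\avg{X(2z-\cdot)\,Y}_z.
\end{equation}
The minimum over $\xi$ is attained at $\xi_z=-(\bar X+\bar Y)(z)$, where
\begin{equation}\label{minimum}
\begin{aligned}
S(z,\xi_z)&=\Gamma(z)-|\bar Y(z)-\bar X(z)|^2,\\
\Gamma(z)&:=2\avg{XY}_z+2\avg{X(2z-\cdot)\,Y}_z-4\bar X(z)\cdot\bar Y(z).
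\end{aligned}
\end{equation}
Errors will be measured by the local energy
\[ E(z)=1+\rho^{-d}\sum_{|y-z|_\infty\le3\rho}\big(X(y)^2+Y(y)^2\big). \]
We have $|\xi_z|\le CE(z)^{1/2}$, and Lemma~\ref{energy} gives $\sum_{z\in2K}E(z)\le CL^d$.

\begin{lemma}\label{minty}
For every $z\in\frac12\Z^d\cap2K$ we have $S(z,\xi_z)\ge-C$. If $z$ is generic, then $S(z,\xi_z)\ge-C\epsilon E(z)$.
\end{lemma}

\begin{proof}
The first claim follows from the pointwise inequality
\[ (\xi+X^z)(\xi+Y^z)\ge-\tfrac14(Y^z-X^z)^2. \]
We prove the second in four steps.

\emph{Step 1: the reflection symmetry.} Among the first $q$ entries of the standard stack, the numbers equal to $e_i$ and to $-e_i$ are
\[ N_i^+(q)=\Big\lfloor\frac{q+2d-i}{2d}\Big\rfloor,\qquad N_i^-(q)=\Big\lfloor\frac{q+d-i}{2d}\Big\rfloor. \]
Use these formulas for all $q\in\Z$. For an integer-valued function $v$ and an edge $y$ of type $i$, put
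\[ J[v](y)=N_i^-(v(y^+))-N_i^+(v(y^-)). \]
Then $J=J[u]$ on edges with both endpoints in $5K$. For $a,m\in\Z^d$ define
\[ u'(x)=u(a-x)+d+2d\,m\cdot x,\qquad U'=u'/2d. \]
The identities $N_i^-(q+d)=N_i^+(q)$ and $N_i^+(q+d)=N_i^-(q)+1$ give
\begin{equation}\label{reflect}
J[u'](y)+\tfrac12=m-\big(J[u](a-y)+\tfrac12\big),\qquad\nabla U'(y)=m-\nabla U(a-y).
\end{equation}
This is where the hypothesis $\varepsilon_{k+d}=-\varepsilon_k$ enters.

Let $\Theta=J[u]-J[u']$. We will choose $z':=a/2$ within $O(V)$ of $z$, and work within distance $O(\rho)$ of $z'$. In that region $\dv J[u]=1$, and $\dv J[u']=1$ by (\ref{reflect}). So $\dv\Theta=0$. By (\ref{XY}) and (\ref{reflect}),
\begin{equation}\label{zeta}
\nabla(U-U')=\zeta+X^{z'},\qquad\Theta=\zeta+Y^{z'},
\end{equation}
where $\zeta(y)=\nabla F(y)+\nabla F(a-y)+2p-m$.

\emph{Step 2: the choice of $a$ and $m$.} On $5K$ we have $F-f=O(1)$ by (\ref{Ff}). Also $\Delta(F-f)=O(r^{-2})$ there, since $\Delta F=1$ and the continuum Laplacian of $f$ equals $1$. The interior gradient estimate for the discrete Poisson equation gives $\nabla F(y)=\partial_if(y)+O(1/L)$ for edges $y\in3K$ of type $i$.

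Take $z'=z+j/2$ with $j\in\Z^d$ and $|j|_\infty\le V$. Expand $\partial f$ about $z'$. The linear terms at $y$ and at $a-y$ cancel, so for $|y-z'|_\infty\le\rho+2$,
\begin{align*}
\zeta&=2\partial f(z')+2p-m+O(\rho^2/r+1/L)\\
&=2\partial f(z)+H(z)j+2p-m+O(\epsilon).
\end{align*}
Since $z$ is generic, we can choose $j$ and $m$ so that $\zeta=\xi_z+O(\epsilon)$ on this region.

\emph{Step 3: monotonicity.} Let $k=\lfloor U-U'\rfloor$. Each $N_i^\pm$ is nondecreasing and increases by $1$ when its argument increases by $2d$. Hence
\[ N_i^\pm(u(x))-N_i^\pm(u'(x))\in\{k(x),\,k(x)+1\}, \]
and so $|\Theta-\nabla k|\le1$ on every edge. Because $\nabla k$ is an integer, it follows that
\[ \Theta\,\nabla k\ge0\quad\text{on every edge.} \]
Apply (\ref{parts1}) with $\psi=\phi(\cdot-z')$, $Z=\Theta$ and $v=U-U'-k$, which takes values in $[0,1)$. We obtain
\[ \avg{\Theta\,\nabla(U-U')}_{z'}\ge-C\rho^{-d-1}\sum_{|y-z'|_\infty\le\rho+1}|\Theta(y)|\ge-CE(z)/\rho. \]
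By (\ref{zeta}) and Step 2, the left side equals $S(z',\xi_z)+O(\epsilon E(z))$. Thus $S(z',\xi_z)\ge-C\epsilon E(z)$.

\emph{Step 4: moving the center back.} Consider (\ref{expand}) at $(z',\xi_z)$. Replacing the weight $\phi(\cdot-z')$ by $\phi(\cdot-z)$ in each average changes the total by $O(E(z)V/\rho)$, by Cauchy--Schwarz. It remains to replace $X(2z+j-y)$ by $X(2z-y)$ in the last term. The field $y\mapsto X(2z-y)$ is a gradient, and the other field is its translate by $-j$. Since $\dv Y=0$, (\ref{parts2}) shows that this replacement also costs $O(E(z)V/\rho)$. Hence $S(z,\xi_z)=S(z',\xi_z)+O(\epsilon E(z))$, which proves the lemma.
\end{proof}

Fix a function $\psi$ on $\R^d$ with $1_K\le\psi\le1_{2K}$ and Lipschitz constant $O(1/L)$.

\begin{lemma}\label{average}
We have $\sum_{z\in\frac12\Z^d}\psi(z)\Gamma(z)=O(\rho L^{d-1})$.
\end{lemma}

\begin{proof}
Each of $\avg{XY}_z$, $\avg{X(2z-\cdot)\,Y}_z$ and $\bar X(z)\cdot\bar Y(z)$ has the form
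\[ \sum_y\sum_{t\in\Z^d}\kappa(y-z,t)\,X(y+t)Y(y). \]
The respective kernels $\kappa(q,t)$, defined on $\frac12\Z^d\times\Z^d$, are
\[ \phi(q)1_{\{t=0\}},\qquad\phi(q)1_{\{t=-2q\}},\qquad\phi(q)\phi(q+t). \]
All three are nonnegative, vanish unless $|q|_\infty,|t|_\infty\le2\rho$, and have total mass $2^d$. Summing against $\psi(z)$ produces
\[ \sum_{q,t}\kappa(q,t)\sum_y\psi(y-q)X(y+t)Y(y). \]
In the inner sum, replace $\psi(y-q)$ by $\psi(y)$ using the Lipschitz bound. Then replace $X(y+t)$ by $X(y)$ using (\ref{parts2}). By Lemma~\ref{energy}, each replacement costs $O(\rho L^{d-1})$. So all three sums equal $2^d\sum\psi XY+O(\rho L^{d-1})$. Their coefficients in $\Gamma$ are $2$, $2$ and $-4$, and the main terms cancel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cancel}]
Lemmas~\ref{generic} and~\ref{minty} give
\[ \sum_z\psi(z)S(z,\xi_z)\ge-C\epsilon\sum_{z\in2K}E(z)-C\epsilon L^d\ge-C\epsilon L^d. \]
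By (\ref{minimum}) and Lemma~\ref{average},
\[ \sum_{z\in K}|\bar Y(z)-\bar X(z)|^2\le\sum_z\psi(z)\big(\Gamma(z)-S(z,\xi_z)\big)\le C\epsilon L^d. \]
The field $Y-X=\beta+\frac12$ is bounded, and $\phi$ has sum $2^d$ over $\frac12\Z^d$. Therefore
\[ \int_Kb=2^{-d}\sum_{z\in K}\big(\bar Y(z)-\bar X(z)\big)+O(\rho L^{d-1}). \]
By Cauchy--Schwarz, the right side is $O(\epsilon^{1/2}L^d)$. Since $\epsilon^{1/2}=(s/L)^\delta$, the proposition follows.
\end{proof}

\end{document}
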